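\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\PBord}{\mathrm{PBord}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
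\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\step}[1]{\par\textbf{#1}\ }

\title{A note on the completion of the $(\infty,n)$-category of bordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this note we compute the space of objects of the $(\infty,n)$-category of bordisms with an arbitrary tangential structure. For $n\neq4$ it is the free $E_\infty$-space on the piecewise linear frame bundle of the structure; in the framed case, on $\PL(n)$. For $n=4$ there is one further term, which vanishes exactly when the Schoenflies conjecture holds. To prove this we construct a piecewise linear $(\infty,n)$-category of bordisms and show that it is equivalent to the smooth one with the same tangential structure. The Cobordism Hypothesis is not used.
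\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A fully extended topological field theory is a symmetric monoidal functor out of an $(\infty,n)$-category of bordisms. Baez and Dolan \cite{BD} conjectured that in the framed case such a functor is determined by its value on a point. Lurie \cite{Lurie} formulated this Cobordism Hypothesis in terms of complete $n$-fold Segal spaces and outlined a proof; see also \cite{GP}. A precise construction of the bordism category is due to Calaque and Scheimbauer \cite{CS}. For a tangential structure $\xi\colon X\to BO(n)$ they build a symmetric monoidal $n$-fold Segal space $\PBord_n^\xi$ out of embedded manifolds, and they define $\Bord_n^\xi$ to be its completion.

In this last step the geometric description of the levels is lost. Completion is known to be unnecessary for $n\le2$, and to be necessary for $n\geq6$ because there are non-trivial $h$-cobordisms, see \cite[2.2.8]{Lurie} and \cite[Section 5]{CS}. But these sources do not identify even the space of objects $\iota\Bord_n^\xi$. Before completion it is the space of finite sets of points with $\xi$-structure. Completion adds a path for every invertible 1-bordism, a homotopy for every invertible 2-bordism, and so on.

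The main goal of this note is to compute this space, for all $n$ and all $\xi$. Write $\Sym$ for the free $E_\infty$-space functor and $u\colon BO(n)\to B\PL(n)$ for the usual map. In Theorem \ref{thm objects} we prove that
$$\iota\Bord_n^\xi\simeq\Sym\big(P_n\times_{B\PL(n)}X\big),\qquad P_n\simeq\begin{cases}*&n\neq4,\\K(\Sch,4)&n=4,\end{cases}$$
where $\Sch$ is the group of homotopy 4-spheres which are invertible under connected sum. For $n\neq4$ the unoriented and framed cases read
$$\iota\Bord_n\simeq\Sym\big(\PL(n)/O(n)\big),\qquad\iota\Bord_n^\fr\simeq\Sym\big(\PL(n)\big).$$
It follows that completion changes the space of objects if and only if $n\geq4$. The oriented and framed versions of $\PBord_n$ are complete if and only if $n\le3$.

The computation rests on a statement about the whole higher category. We construct $(\infty,n)$-categories of piecewise linear (PL) and of topological bordisms, and in Theorem \ref{thm smoothing} we prove that for all $n$ and $\xi$ there is a symmetric monoidal equivalence
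$$\Bord_n^\xi\simeq\Bord_n^{\PL,u\xi}.$$
In particular $\PL(n)$ acts on $\Bord_n^\fr$. The analogous comparison with topological bordisms fails for every $n\geq4$.

The closest earlier work is Remark 2.4.30 of \cite{Lurie}. There Lurie asserts, without proof, that framed smooth and framed PL bordisms form equivalent $(\infty,n)$-categories, and that for $n\neq4$ the group $\PL(n)$ is their automorphism group. He also ties the case $n=4$ to the Schoenflies conjecture and notes that the action does not extend to $\Top(n)$ for $n\geq5$. These predictions, and the idea of using smoothing theory, are his. They enter for instance the proposal for higher dagger structures in \cite{Dagger}, but we know of no proof in the literature. Our results prove the comparison and the computation behind them, for arbitrary tangential structures and with the exact answer in dimension four. Two things remain open here. We do not compute $\Sch$. Moreover, for $n\neq4$ we show unconditionally only that $\PL(n)$ is a retract of the space of automorphisms of $\Bord_n^\fr$; that it is the whole space still requires the Cobordism Hypothesis.

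The space obtained from $\Bord_n$ by inverting all morphisms, rather than discarding the non-invertible ones, was identified by Schommer-Pries \cite{SP}. Non-extended PL and topological bordism categories were studied by Gomez Lopez \cite{GL} and by Gomez Lopez and Kupers \cite{GLK}, who also use smoothing theory. A different construction of higher bordism categories has recently been given by Haugseng and Nikolaus \cite{HN}, who leave aside the comparison with \cite{CS}.

\step{Organization of the paper.}
Part I contains the higher category theory. Section \ref{sec cores} collects facts about the space of objects of a completion. Section \ref{sec intervals} produces $n$-fold Segal spaces from presheaves on a poset of intervals, which lets us keep the cuts of a bordism fixed.

Part II is geometric. In Section \ref{sec cells} we define smooth, PL and topological bordisms in a uniform way, and in Section \ref{sec comparison} we check that the smooth version agrees with that of \cite{CS}. Section \ref{sec smoothing} compares smooth and PL bordisms. We determine the invertible bordisms in Section \ref{sec invertible} and the space of objects in Section \ref{sec objects}. Finally, Section \ref{sec TFT} gives the consequences for framed field theories.

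\step{Conventions.}
\begin{enumerate}
\item We assume $n\geq1$. Limits, colimits and fibers of spaces are homotopy limits, colimits and fibers. A simplicial groupoid is identified with its classifying space, and $\Sym(Z)=\coprod_{m\geq0}(Z^m)_{h\Sigma_m}$.
\item $\CAT$ stands for $\Diff$, $\PL$ or $\Top$. We write $\PL(n)$ and $\Top(n)$ for the automorphism groups of $\R^n$, and $\CAT(n)$ means $O(n)$ in the smooth case. A \emph{PD homeomorphism} from a PL manifold to a smooth one is a homeomorphism which is a smooth immersion on each simplex of some triangulation.
\item An $l$-simplex of a space of isomorphisms or embeddings is a map of the same kind between the products with $\Delta^l$, over $\Delta^l$. A subscript $\partial$ indicates agreement with given data near the boundary. In that situation corners may be rounded, and we do so tacitly.
\end{enumerate}

\part{Cores of $n$-fold Segal spaces}

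\section{Completions and their spaces of objects}\label{sec cores}

We use $n$-fold Segal spaces and Dwyer--Kan equivalences as in \cite[Section 2]{CS}. Recall that the completion map $\C\to\widehat\C$ is a Dwyer--Kan equivalence, that completion preserves finite products, and that a Dwyer--Kan equivalence between complete objects is a levelwise equivalence. A space, viewed as a constant $n$-fold simplicial space, is complete.

\subsection{Morphisms with prescribed boundary}

\begin{defn}
Let $\C$ be an $n$-fold Segal space and $0\le k\le n$. The space of \emph{$k$-morphisms} is $\C_{(k)}=\C_{1,\dots,1,0,\dots,0}$, with $k$ ones. The faces of the cube $[0,1]^k$ index a diagram of levels of $\C$, and we let $\partial\C_{(k)}$ be its limit over the proper faces. For $b\in\partial\C_{(k)}$ we write $\C(b)$ for the fiber of $\C_{(k)}\to\partial\C_{(k)}$ over $b$.
\end{defn}

We have $\partial\C_{(0)}=*$, and essential constancy gives $\partial\C_{(k)}\simeq\C_{(k-1)}\times_{\partial\C_{(k-1)}}\C_{(k-1)}$. Thus $b$ is a pair of parallel $(k-1)$-morphisms.

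\begin{lemma}\label{lem DK}
Let $f\colon\C\to\D$ be a map of $n$-fold Segal spaces. Suppose that for every $b\in\partial\C_{(k)}$ the map $\C(b)\to\D(fb)$ is surjective on $\pi_0$ if $k<n$, and an equivalence if $k=n$. Then $f$ is a Dwyer--Kan equivalence.
\end{lemma}

\begin{proof}
The case $k=0$ gives essential surjectivity. The remaining cases say that the maps $\Hom_\C(x,y)\to\Hom_\D(fx,fy)$ of $(n-1)$-fold Segal spaces satisfy the same hypothesis. We conclude by induction on $n$.
\end{proof}

\subsection{The core}

\begin{defn}
The \emph{core} of $\C$ is $\iota\C=\widehat\C_{0,\dots,0}$. A $k$-morphism of $\C$ is \emph{invertible} if its image in $\widehat\C$ is.
\end{defn}

Since $\C\to\widehat\C$ is a Dwyer--Kan equivalence, invertibility can be tested in $\C$ by downward induction. Two $n$-morphisms in $\C(b)$ are \emph{equivalent} if they lie in the same component. For $k<n$, two $k$-morphisms are \emph{equivalent} if there is an invertible $(k+1)$-morphism between them. A $k$-morphism is invertible if and only if it has a left and a right inverse up to equivalence.

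The set $\pi_0\iota\C$ consists of the equivalence classes of objects. By completeness, $\Omega_x\iota\C$ is the union of the invertible components of $\iota\Hom_\C(x,x)$. Let $b_k$ be the boundary of the identity $k$-morphism of an object $x$. Iterating, we find
\begin{equation}\label{eq homotopy groups}
\begin{aligned}
\pi_k(\iota\C,x)&=\{\text{invertible morphisms in }\C(b_k)\}/\text{equivalence}&&\text{for }1\le k\le n,\\
\pi_{n+j}(\iota\C,x)&=\pi_j(\C(b_n),\id)&&\text{for }j\geq1.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem core}
Let $\C$ be an $n$-fold Segal space.
\begin{enumerate}
\item Let $\D\subset\C$ be an $n$-fold Segal space which is levelwise a union of components. Suppose it contains all objects, and every invertible morphism whose boundary lies in $\D$. Then $\iota\D\simeq\iota\C$.
\item Given spaces $Z,Z'$ and maps $\C\to Z\leftarrow Z'$, we have $\iota(\C\times_ZZ')\simeq\iota\C\times_ZZ'$.
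\item We have $\iota\Sym(\C)\simeq\Sym(\iota\C)$, where $\Sym(\C)$ is formed levelwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If a $k$-morphism of $\D$ is invertible in $\C$, then its inverse lies in $\D$, and so do the equivalences from the two composites to the identities. By downward induction on $k$ it is invertible in $\D$. Now compare $\pi_0$ and the groups \eqref{eq homotopy groups}.

(2) The map $\C\to Z$ factors through $\widehat\C$, and $\widehat\C\times_ZZ'$ is complete. So it suffices to show that $\C\times_ZZ'\to\widehat\C\times_ZZ'$ is a Dwyer--Kan equivalence. On objects it is a base change of $\C_{0,\dots,0}\to\iota\C$, hence surjective on $\pi_0$. On morphisms it is a map of the same form for $\Hom_\C(x,y)$, with $Z$ and $Z'$ replaced by path spaces. Induction on $n$ finishes the proof.

(3) Both sides lie over $\coprod_mB\Sigma_m$. By (2), the fibers are $\iota(\C^m)\simeq(\iota\C)^m$.
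\end{proof}

\section{$n$-fold Segal spaces from presheaves on intervals}\label{sec intervals}

Let $\A$ be the poset of non-empty finite unions of compact intervals in $\R$ of positive length, ordered by inclusion. The components of $A\in\A$ are its \emph{intervals}, and the bounded components of $\R\setminus A$ are its \emph{gaps}. For $A=(A_1,\dots,A_k)\in\A^k$, let $B_i$ be the interior of the convex hull of $A_i$, and put $B(A)=B_1\times\dots\times B_k$.

\begin{defn}
A presheaf of spaces $F$ on $\A^n$ is a \emph{Segal presheaf} if the following hold.
\begin{enumerate}
\item[(F1)] If $A'\subset A$ and each interval of each $A_i$ contains exactly one interval of $A'_i$, then $F(A)\to F(A')$ is an equivalence.
\item[(F2)] Let $J$ be an interval of $A_i$. Form $A^-$, $A^+$ and $A^0$ by keeping in $A_i$ only the intervals $\le J$, only those $\geq J$, and only $J$, respectively. Then $F(A)\to F(A^-)\times_{F(A^0)}F(A^+)$ is an equivalence.
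\item[(F3)] If $A_i$ is connected, $A'\subset A$, and $A'_j=A_j$ for $j\le i$, then $F(A)\to F(A')$ is an equivalence.
\end{enumerate}
\end{defn}

Let $\J_k$ be the poset of tuples $I=(I_0,\dots,I_k)$ of compact intervals of positive length whose left endpoints and right endpoints are both weakly increasing, ordered by termwise inclusion. These tuples are the points of the space $\mathrm{Int}_k$ of \cite[Section 4]{CS}. Deleting and repeating intervals makes $\J_\bullet$ a simplicial poset. For $\vec k=(k_1,\dots,k_n)$ put $\J_{\vec k}=\prod_i\J_{k_i}$, and for $I\in\J_{\vec k}$ let $|I|\in\A^n$ be given by the union of the intervals in each direction. We call $I$ \emph{disjoint} if in each direction its intervals are pairwise disjoint.

A simplicial operator $g$ satisfies $|g^*I|\subset|I|$. Hence a presheaf $F$ on $\A^n$ determines an $n$-fold simplicial space
$$(NF)_{\vec k}=\colim_{I\in\J_{\vec k}^{op}}F(|I|).$$

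\begin{prop}\label{prop N}
If $F$ is a Segal presheaf, then $F(|I|)\to(NF)_{\vec k}$ is an equivalence for every disjoint $I$, and $NF$ is an $n$-fold Segal space.
\end{prop}

\begin{proof}
Fix any $I\in\J_{\vec k}$. Consider the set of all $(t^i_j)$ such that $t^i_j$ lies in the interior of $I^i_j$ and $t^i_0<\dots<t^i_{k_i}$. It is open and convex, and it is non-empty since the endpoints are ordered. For disjoint $I'\subset I$, the open boxes $\prod_{i,j}\operatorname{int}I'^i_j$ cover this set, and those containing a given point form a cofiltered poset. By the Seifert--van Kampen theorem \cite[A.3.1]{HA}, the poset of disjoint $I'\subset I$ is weakly contractible.

Thus the colimit may be taken over the poset of disjoint tuples. The same argument shows that this poset is weakly contractible, and by (F1) the presheaf $F$ inverts all its morphisms. This proves the first claim. The Segal condition is now (F2), and essential constancy is (F3).
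\end{proof}

\begin{rem}\label{rem composition}
Under these equivalences, composition forgets a middle interval. Identities arise by restricting from one interval to two disjoint subintervals of it.
\end{rem}

\part{The completed $(\infty,n)$-category of bordisms}

\section{Smooth, piecewise linear and topological bordisms}\label{sec cells}

\subsection{Cells}

Fix a set $\mathbb U$ of cardinality greater than the continuum. It carries no topology. Its only purpose is to make restriction strictly functorial and to turn product structures into properties.

\begin{defn}\label{def cell}
Let $A\in\A^k$. A \emph{$k$-dimensional $\CAT$ cell over $A$} is a $\CAT$ $k$-manifold $M$ without boundary, whose underlying set is a subset of $\mathbb U\times B(A)$, such that:
\begin{enumerate}
\item the projection $p=(p_1,\dots,p_k)\colon M\to B(A)$ is continuous and proper;
\item for every $i$ and every interval $J$ of $A_i$ there are an open interval $U\supset J$ and an $(i-1)$-dimensional cell $M_J$ over $(A_1,\dots,A_{i-1})$ such that, as $\CAT$ manifolds,
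$$p_i^{-1}(U)=M_J\times(U\cap B_i)\times B_{i+1}\times\dots\times B_k.$$
\end{enumerate}
An \emph{isomorphism of cells} is a $\CAT$ isomorphism which preserves $p_i^{-1}(G)$ for every gap $G$ of every $A_i$, and which has the form $g_J\times\id$ over a neighborhood of every interval $J$. In a family, this neighborhood must be independent of the parameter. \emph{PD isomorphisms} from a PL cell $K$ to a smooth cell $M$ are defined in the same way, and form a simplicial set $\PD(K,M)$.
\end{defn}

Note that an isomorphism need not commute with $p$ over the gaps. For $A\in\A^n$ let $F^\CAT(A)$ be the simplicial groupoid of $n$-dimensional cells over $A$. PL and smooth isomorphisms act on $\PD(K,M)$ from the two sides, and we put
$$F^\PD(A)=\colim_{(K,M)\in F^\PL(A)\times F^\Diff(A)}\PD(K,M).$$
For $A'\subset A$ the open subset $M|A'=p^{-1}B(A')$ is a cell over $A'$, and isomorphisms restrict. We obtain presheaves and forgetful maps
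$$F^\Diff\longleftarrow F^\PD\longrightarrow F^\PL\longrightarrow F^\Top.$$

\subsection{Skeleta and fillings}

Let $M$ be a $k$-dimensional cell. The family $\partial M=(M_J)_J$ determines the germ of $M$ along its \emph{walls} $\bigcup_ip_i^{-1}(A_i)$. The rest of $M$ consists of the compact manifolds with corners $p^{-1}(\overline G)$, one for each \emph{gap box} $G=G_1\times\dots\times G_k$, where $G_i$ is a gap of $A_i$.

A \emph{filling} of $\partial M$ over $G$ is a compact $\CAT$ $k$-manifold $W$ with corners, together with an identification of its germ along $\partial W$ with the germ prescribed by $\partial M$ over $\partial G$. The space of fillings is $\coprod_{[W]}B\Aut_\partial(W)$. In the PD case it is the colimit of $\PD_\partial(K,W)$ over PL fillings $K$ and smooth fillings $W$.

For $-1\le k<n$, a \emph{$k$-skeleton} over $A\in\A^n$ is a family of cells $M_J$ as in Definition \ref{def cell}, for the intervals $J$ of $A_1,\dots,A_{k+1}$, with $(M_J)_{J'}=M_{J'}$ whenever the left side is defined. Let $F_k(A)$ be the space of $k$-skeleta, formed as above from compatible families of isomorphisms, and put $F_n=F$. This gives a tower $F=F_n\to\dots\to F_{-1}=*$ of presheaves.

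\begin{lemma}\label{lem tower}
In each of the cases $\Diff$, $\PL$, $\Top$ and $\PD$, the fiber of $F_k(A)\to F_{k-1}(A)$ is the product of the spaces of fillings over all pairs $(G,J)$. Here $G$ is a gap box of $(A_1,\dots,A_k)$ and $J$ is an interval of $A_{k+1}$; for $k=n$ the index $J$ is omitted.
\end{lemma}

\begin{proof}
We first show that restricting isomorphisms $M\to M'$ of $k$-dimensional cells to isomorphisms $\partial M\to\partial M'$ is a Kan fibration. In the smooth case this is the isotopy extension theorem. In the other cases, suppose that a family $f(s,x)$ is given on all of $M$ for $s$ in a horn $\Lambda\subset\Delta^l$, and near the walls for $s\in\Delta^l$. Choose PL functions $\mu_i\colon\R\to[0,1]$ which equal $1$ near $A_i$ and are supported where $f$ has product form. Put $\mu=\max_i\mu_i\circ p_i$. Let $r_t$ be a PL deformation retraction of $\Delta^l$, from $r_1=\id$ to a retraction $r_0$ onto $\Lambda$. Every $f(s,-)$ preserves the functions $\mu_i\circ p_i$. Therefore
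$$(s,x)\longmapsto f\big(r_{\mu(x)}(s),x\big)$$
is a family of isomorphisms, and it extends the given data. In the PD case its differential is injective on simplices: a vector in the kernel is killed by $ds$ and by $d\mu$, hence by the differential of some $f(s',-)$.

It follows that the fiber over a $(k-1)$-skeleton $b$ is the space of families $(M_J)_J$ of $k$-dimensional cells with identifications $\partial M_J\cong b$, and isomorphisms respecting these identifications. Such an isomorphism is the same as an isomorphism of fillings for each $(G,J)$. Finally, every family of fillings comes from cells. Indeed, since $G$ is convex, the map $p$ extends from the germ along $\partial W$ to a map $W\to\overline G$ taking the interior to $G$, and the points of $W$ away from the germ can be labelled by unused elements of $\mathbb U$.
\end{proof}

\begin{prop}\label{prop Segal}
$F^\Diff$, $F^\PL$ and $F^\Top$ are Segal presheaves.
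\end{prop}

\begin{proof}
If $A_i=J$ is connected, then cells and their isomorphisms have the form $M_J\times B_i\times\dots\times B_n$ and $g_J\times\id$. This gives (F3). We prove (F1) and (F2) for $F_k$ by induction on $k$, by checking them on the fibers in Lemma \ref{lem tower}.

For (F1) we may assume, by two-out-of-three, that $A'$ lies in the interior of $A$. Each gap box $G$ of $A$ lies in a unique gap box $G'$ of $A'$. The map on fillings glues on the piece over $\overline{G'}\setminus G$, which is determined by the skeleton. Moving the endpoints one at a time attaches a collar to one face at a time, so this piece is an external collar. Gluing on a collar is an equivalence of spaces of fillings.

For (F2), the maps on fibers are projections, so it suffices to see that the set of pairs $(G,J)$ for $A$ is the pushout of those for $A^-$ and $A^+$ along that for $A^0$. If $k+1<i$ the four sets agree. If $k+1=i$ this holds because it holds for the intervals of $A_i$. If $k\geq i$ it holds because $A_i^0$ has no gaps, and each gap of $A_i$ is a gap of exactly one of $A_i^\pm$.
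\end{proof}

\subsection{Tangential structures and the symmetric monoidal structure}\label{sec structures}

Consider the simplicial category whose objects are the smooth and the PL $n$-manifolds without boundary. Its morphisms are the smooth, the PL, and the PD open embeddings; there are none from a smooth to a PL manifold. The endomorphism monoids of the smooth and the PL $\R^n$ are equivalent to $O(n)$ and $\PL(n)$, and the PD embeddings between the two form a bimodule equivalent to $\PL(n)$ \cite{KL,LR}. This bimodule defines $u\colon BO(n)\to B\PL(n)$.

For any object $M$, the embeddings of the PL $\R^n$ into $M$ form a $\PL(n)$-space with homotopy orbits $M$. This gives a map $\tau_M\colon M\to B\PL(n)$, functorial in $M$, which classifies the tangent microbundle. For smooth $M$, the smooth $\R^n$ similarly gives $TM\colon M\to BO(n)$, and composition of embeddings identifies $u\circ TM$ with $\tau_M$. Topological manifolds are treated in the same way, using \cite{Kister}.

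For $\theta\colon X\to B\CAT(n)$ and a $\CAT$ $n$-manifold $M$, let $\Str_\theta(M)$ be the space of lifts along $\theta$ of the map classifying the tangent bundle. This is contravariant for open embeddings. It satisfies descent for open covers, and it inverts those open embeddings which are homotopy equivalences. Put
$$F^{\CAT,\theta}(A)=\colim_{M\in F^\CAT(A)}\Str_\theta(M).$$
Restriction of cells is given by open inclusions which are natural for isomorphisms, so this is a presheaf. It is a Segal presheaf by Proposition \ref{prop Segal}: the inclusions in (F1) and (F3) are homotopy equivalences, and those in (F2) form an open cover by two sets with intersection $M|A^0$.

For $\xi\colon X\to BO(n)$ we define $F^{\PD,\xi}$ using $\Str_\xi$ of the smooth cell. A PD isomorphism $K\to M$ induces $\Str_\xi(M)\to\Str_{u\xi}(K)$, so there are maps
\begin{equation}\label{eq zigzag}
F^{\Diff,\xi}\longleftarrow F^{\PD,\xi}\longrightarrow F^{\PL,u\xi}.
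\end{equation}

For $m\geq0$ let $F\langle m\rangle$ be the variant of any of these presheaves in which cells carry a locally constant function to $\{1,\dots,m\}$. A map of finite pointed sets relabels the components and discards those sent to the base point. The map $F\langle m\rangle\to F^m$ is an equivalence, because any $m$ cells are isomorphic to disjoint ones. We thus have $\Gamma$-objects as in \cite[Sections 3 and 7]{CS}, and \eqref{eq zigzag} consists of maps of $\Gamma$-objects.

\begin{defn}
Let $\PBord_n^{\CAT,\theta}=NF^{\CAT,\theta}$. Its completion $\Bord_n^{\CAT,\theta}$ is the symmetric monoidal \emph{$(\infty,n)$-category of $\CAT$ bordisms with $\theta$-structure}. It is functorial in $\theta$. We omit $\theta$ if it is the identity, and write $\fr$ if $X$ is a point.
\end{defn}

\begin{lemma}\label{lem morphisms}
Let $\C=NF$, where $F$ is $F^{\CAT,\theta}$ or $F^{\PD,\xi}$. A point $b\in\partial\C_{(k)}$ consists of a boundary germ of dimension $k$ and a structure on its product with $\R^{n-k}$. The space $\C(b)$ is the space of fillings $W$ together with an extension of this structure to $W\times\R^{n-k}$. Composition is gluing, and identities are cylinders.
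\end{lemma}

In the PD case this uses that $F^{\PD,\xi}$ is a Segal presheaf. We will prove this in the first step of Theorem \ref{thm smoothing}, using only Lemma \ref{lem tower}.

\begin{proof}
Choose $A$ with two intervals in each of the first $k$ directions and one in each of the others. Then $\C_{(k)}\simeq F(A)$. A cell over $A$ is the product of a box with a $k$-dimensional cell, which has a single gap box.

Suppose first that there is no structure. By Lemma \ref{lem tower}, $F_{k-1}(A)$ is the fiber product over $F_{k-2}(A)$ of two copies of the space of $(k-1)$-dimensional cells. By induction on $k$ it is therefore $\partial\C_{(k)}$, and Lemma \ref{lem tower} identifies $\C(b)$.

The restrictions of a cell to the proper faces of the cube form an open cover of the interior of the walls in the first $k$ directions. By descent, the limit of their spaces of structures is the space of structures on the boundary germ. This gives the structured case. The last sentence is Remark \ref{rem composition}.
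\end{proof}

\section{Comparison with the definition of Calaque and Scheimbauer}\label{sec comparison}

Recall from \cite[Sections 5 and 9]{CS} that a point of $(\PBord_n)_{\vec k}$ consists of $I\in\J_{\vec k}$ and a closed, bounded $n$-dimensional submanifold $M\subset V\times B(|I|)$, where $V\subset\R^\infty$ is finite-dimensional. It is required that $p\colon M\to B(|I|)$ be proper, and that $p_{\geq i}=(p_i,\dots,p_n)$ be submersive wherever $p_i$ lies in one of the intervals $I^i_j$. Simplices are smooth families in which both $M$ and $I$ vary. We parametrize them by compact simplices, which does not affect the homotopy types. In $\PBord_n^\xi$ the manifolds also carry a bundle map from the tangent bundle to $\xi$.

\begin{prop}\label{prop comparison}
There is a zigzag of levelwise equivalences of symmetric monoidal $n$-fold Segal spaces between $\PBord_n^{\Diff,\xi}$ and $\PBord_n^\xi$, natural in $\xi$.
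\end{prop}

\begin{proof}
Let $E(A)$ be the simplicial set of smooth families of submanifolds of $V\times B(A)$, for finite-dimensional $V\subset\R^\infty$, which are proper over $B(A)$ and are products near the intervals as in Definition \ref{def cell}(2). We ignore structures and labels until the last step.

\step{Step 1: $E$ is equivalent to $F^\Diff$.}
For a smooth cell $M$, let an $l$-simplex of $\Emb(M)$ be an isomorphism of families of cells from $M\times\Delta^l$ to an $l$-simplex of $E(A)$. Work up through the skeleta, one compact filling at a time. The Whitney embedding theorem relative to the boundary shows that $\Emb(M)$ is contractible. Ehresmann's theorem relative to the boundary shows that every simplex of $E(A)$ arises from some $\Emb(M)$. Since $\Aut(M)$ acts freely on $\Emb(M)$, with quotient a component of $E(A)$, both maps in
$$E(A)\longleftarrow\colim_{M\in F^\Diff(A)}\Emb(M)\longrightarrow F^\Diff(A)$$
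are equivalences. They are natural in $A$.

\step{Step 2: a map $NE\to\PBord_n$.}
In the Bousfield--Kan model, an $l$-simplex of $(NE)_{\vec k}$ is a chain $I(0)\supset\dots\supset I(l)$ in $\J_{\vec k}$ together with an $l$-simplex $M$ of $E(|I(0)|)$. Over the point of $\Delta^l$ with barycentric coordinates $s_j$, take the intervals $I(s)=\sum_js_jI(j)$, formed endpoint by endpoint, and restrict $M$ to their box. Since $I(s)\subset I(0)$, this is a simplex of $\PBord_n$. The construction commutes with all simplicial operators.

By Proposition \ref{prop N}, it remains to show that the inclusion $E(|I|)\to(\PBord_n)_{\vec k}$ is an equivalence for one disjoint $I$.

\step{Step 3: fixing the intervals.}
Let $P(I)\subset(\PBord_n)_{\vec k}$ be the subspace where the intervals equal $I$. Shrink the $j$th interval $[a_j,b_j]$ in the $i$th direction linearly to a small interval around $a_j+\frac{j+1}{k_i+2}(b_j-a_j)$, and restrict the manifold accordingly. This deforms $(\PBord_n)_{\vec k}$ into the subspace where the intervals are disjoint, and preserves that subspace. By reparametrizing the coordinate axes, the latter is the product of $P(I)$ with the convex space of disjoint tuples. So $P(I)\to(\PBord_n)_{\vec k}$ is an equivalence.

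Choose $I'\subset I$ with each interval in the interior of the corresponding interval of $I$. The restriction $P(I)\to P(I')$ is an equivalence, as it is compatible up to homotopy with the two inclusions.

\step{Step 4: making the walls cylindrical.}
Fix a direction $i$. Choose a smooth $\varphi\colon\R\to[0,1]$ which is supported in the interior of $|I|_i$ and equals $1$ near $|I'|_i$. For each interval $J$ of $|I|_i$, choose an interior point $c_J$ of $J\times B_{i+1}\times\dots\times B_n$. For $t\in[0,1]$ define $\lambda_t\colon B(|I|)\to B(|I|)$ by
$$\lambda_t(x)=\big(x_{<i},\ (1-t\varphi(x_i))\,x_{\geq i}+t\varphi(x_i)\,c_J\big)\qquad\text{if }x_i\in J,$$
and $\lambda_t(x)=x$ if $x_i\notin|I|_i$.

For $M$ in $P(I)$ put $\lambda_t^*M=\{(v,x):(v,\lambda_t(x))\in M\}$. Over $J$ this is a base change of the submersion $p_{\geq i}$. So it is a submanifold on which $p_{\geq i}$, and hence $p_{\geq j}$ for $j>i$, is submersive there. Over an interval in a direction $j<i$ it is likewise a base change of $p_{\geq j}$. Thus $\lambda_t^*M$ lies in $P(I)$. Furthermore, $\lambda_1^*M$ is a product near $|I'|_i$, product conditions in the directions $j<i$ are preserved, and $\lambda_t^*M=M$ if $M$ lies in $E(|I|)$.

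Applying $\lambda_1^*$ for $i=1,\dots,n$ in turn and restricting to $I'$ gives the middle map in
$$E(|I|)\hookrightarrow P(I)\longrightarrow E(|I'|)\hookrightarrow P(I').$$
The composite of the first two maps is the restriction, which is an equivalence by Step 1 and (F1). The composite of the last two is homotopic to the restriction, which is an equivalence by Step 3. By two-out-of-six, $E(|I|)\to P(I)$ is an equivalence.

\step{Step 5: structures and labels.}
The maps in Steps 1 and 2 carry bundle maps and labels along. On each term, forgetting the bundle map is a fibration whose fiber over $M$ is the space of bundle maps $TM\to\xi$, which is naturally equivalent to $\Str_\xi(M)$. So the structured maps are equivalences too. With labels they form maps of $\Gamma$-objects.
\end{proof}

From now on we drop the superscript $\Diff$.

\section{Smoothing piecewise linear bordisms}\label{sec smoothing}

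We need three classical results. They hold in all dimensions, including four.
\begin{enumerate}
\item[(W)] (Whitehead's triangulation theorem in families; \cite[\S10]{Munkres}, \cite{LR,BL}.) Let $W$ be a compact smooth manifold. A PD triangulation given near $\partial W$ extends to a PD homeomorphism $f\colon K\to W$. For every PL manifold $K'$ with the same boundary germ as $K$, the map $f_*\colon\PL_\partial(K',K)\to\PD_\partial(K',W)$ is a weak equivalence.
\item[(S1)] (Smoothing theory, due to Morlet and Burghelea--Lashof \cite{BL}, and on $\pi_0$ to Hirsch--Mazur \cite{HM}.) Let $K$ be a compact PL $k$-manifold with a smoothing near $\partial K$. Let $\Sm_\partial(K)=\colim_W\PD_\partial(K,W)$ be the space of smoothings extending it. Taking tangent bundles is an equivalence from $\Sm_\partial(K)$ to the space of lifts of $\tau_K$ to $BO(k)$ which extend the given lift.
\item[(S2)] (The Cairns--Hirsch product theorem; \cite{HM,BL}.) For $k\le n$ the map $\PL(k)/O(k)\to\PL(n)/O(n)$ is $k$-connected.
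\end{enumerate}
An exposition of this material can be found in \cite{LurieNotes}.

\begin{thm}\label{thm smoothing}
For every $n$ and every $\xi\colon X\to BO(n)$, the maps \eqref{eq zigzag} induce an equivalence of symmetric monoidal $(\infty,n)$-categories
$$\Bord_n^\xi\simeq\Bord_n^{\PL,u\xi},$$
natural in $\xi$.
\end{thm}

\begin{proof}
\step{The left map is an equivalence of presheaves.}
The fiber of the map from PD fillings to smooth fillings over $W$ is $\colim_{K'}\PD_\partial(K',W)$. By (W) this is $\colim_{K'}\PL_\partial(K',K)$, which is contractible. By Lemma \ref{lem tower} and induction over the skeleta, $F^\PD\to F^\Diff$ is an equivalence. Hence so is its base change $F^{\PD,\xi}\to F^{\Diff,\xi}$. In particular $F^{\PD,\xi}$ is a Segal presheaf.

\step{The right map induces a Dwyer--Kan equivalence.}
Put $\C=NF^{\PD,\xi}$ and $\D=NF^{\PL,u\xi}$. Fix $b\in\partial\C_{(k)}$, with image $b'$ in $\partial\D_{(k)}$. By Lemma \ref{lem morphisms}, a point of $\D(b')$ is a pair $(K,s)$. Here $K$ is a PL filling, and $s$ lies in the space $S$ of $u\xi$-structures on $K\times\R^{n-k}$ extending the one given by $b'$. Moreover, $b$ provides a smoothing of $K$ near $\partial K$.

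Let $L$ be the space of lifts of $\tau_{K\times\R^{n-k}}$ to $BO(n)$ which extend the lift given by this smoothing. Composition with $\xi$ is a map $S\to L$. Its fiber over a lift is the space of $\xi$-structures, relative to the boundary, on the corresponding vector bundle. Therefore the part of $\C(b)$ lying over $K$ is $\Sm_\partial(K)\times_LS$. It follows that the fiber of $\C(b)\to\D(b')$ over $(K,s)$ is a fiber of the map
$$\Sm_\partial(K)\longrightarrow L$$
which sends a smoothing to the tangent bundle of its product with $\R^{n-k}$.

For $k=n$ this map is an equivalence by (S1). For $k<n$, the pair $(K,\partial K)$ has cells of dimension at most $k$. By (S2) and obstruction theory, every point of $L$ is then homotopic to the stabilization of a lift to $BO(k)$, and by (S1) the map is surjective on $\pi_0$. Lemma \ref{lem DK} shows that $\C\to\D$ is a Dwyer--Kan equivalence.

Both maps are maps of $\Gamma$-objects, so after completion they are symmetric monoidal equivalences.
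\end{proof}

\begin{rem}
The map $\C\to\D$ is in general not a levelwise equivalence. On framed objects it is $\Sym(O(n))\to\Sym(\PL(n))$. This is the source of the homotopy which completion adds.
\end{rem}

\section{Invertible bordisms}\label{sec invertible}

We view a $k$-morphism as a compact manifold $W\colon N_0\to N_1$, as in Lemma \ref{lem morphisms}. We call it an \emph{$h$-cobordism} if both inclusions $N_i\subset W$ are homotopy equivalences. We write $\overline W\colon N_1\to N_0$ for its reflection in the $k$th direction.

\begin{thm}\label{thm invertible}
Let $1\le k\le n$.
\begin{enumerate}
\item Every invertible $k$-morphism of $\PBord_n^{\CAT,\theta}$ is an $h$-cobordism.
\item If $n\geq5$, every $k$-morphism of $\PBord_n$ or $\PBord_n^\PL$ which is an $h$-cobordism is invertible.
\end{enumerate}
\end{thm}

For $k=n$, part (2) is a theorem of Stallings \cite{Stallings}. We include the short argument.

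\begin{proof}
Both parts are proved by downward induction on $k$.

(1) Let $W'$ be an inverse of $W\colon N_0\to N_1$. If $k=n$, the composite $W\cup_{N_1}W'$ is isomorphic to $N_0\times[0,1]$ relative to the boundary. If $k<n$, the two are joined by an invertible $(k+1)$-morphism, which is an $h$-cobordism by induction. In both cases the two inclusions $N_0\subset W\cup W'$ are homotopy equivalences. The same holds for the two inclusions $N_1\subset W'\cup W$. Now consider
$$N_0\subset W\subset W\cup W'\subset W\cup W'\cup W.$$
The composite of the first two inclusions is an equivalence. The composite of the last two is a cobase change of $N_1\subset W'\cup W$, so it is one as well. By two-out-of-six, $N_0\subset W$ is an equivalence. The argument for $N_1$ is symmetric.

(2) By symmetry it suffices to find a left inverse of an $h$-cobordism $W\colon N_0\to N_1$.

Let $k=n$. Since $n\geq5$, there is an $h$-cobordism $H$ relative to the boundary, from $W$ to some $W'$, whose Whitehead torsion is minus that of $N_0\subset W$. Then $W'$ is again an $h$-cobordism $N_0\to N_1$, and $N_0\subset H$ is a simple equivalence. Decompose $\partial H$ as the union of $N_0\times[0,1]$ and $W\cup_{N_1}\overline{W'}$. This exhibits $H$ as a relative $s$-cobordism of dimension $n+1\geq6$. It is a product by the $s$-cobordism theorem, so $\overline{W'}\circ W$ is isomorphic to the identity of $N_0$ relative to the boundary.

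Let $k<n$. The boundary formed by $\id_{N_0}$ and $\overline W\circ W$ is the double of $W$, so $W\times[0,1]$ is a filling of it. This $(k+1)$-morphism is an $h$-cobordism because $W$ is one. It is invertible by induction, so $\overline W$ is a left inverse of $W$.
\end{proof}

\section{The space of objects of $\Bord_n$}\label{sec objects}

\subsection{The component of the point}

Let $P_n$ and $P_n^\Top$ be the components of the point in $\iota\Bord_n^\PL$ and $\iota\Bord_n^\Top$.

Let $\Sch$ be the abelian group of oriented PL homotopy 4-spheres $\Sigma$ for which there is a $\Sigma'$ with $\Sigma\#\Sigma'\cong S^4$. A locally flat PL 3-sphere in $S^4$ cuts it into two pieces whose cappings are mutually inverse, and every inverse pair arises in this way. So $\Sch=0$ if and only if the PL, or equivalently the smooth, four-dimensional Schoenflies conjecture holds.

\begin{prop}\label{prop point}
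The space $P_n$ is contractible for $n\neq4$, and $P_4\simeq K(\Sch,4)$. The space $P_n^\Top$ is contractible for all $n$.
\end{prop}

\begin{proof}
We use \eqref{eq homotopy groups}. The identity $k$-morphism of the point is the cube $D^k$. Hence $\pi_{n+j}=\pi_jB\Aut_\partial(D^n)$ for $j\geq1$, and this vanishes in the PL and topological cases by the Alexander trick.

For $1\le k\le n$, a class in $\pi_k$ is represented by an invertible filling $W$ of $\partial D^k$. By Theorem \ref{thm invertible}(1), $W$ is contractible. The generalized Poincar\'e conjecture holds for topological manifolds in all dimensions, and for PL manifolds in all dimensions other than four \cite{RS,FQ,MT}. In these cases $W$ is a disk, and by the Alexander trick it is isomorphic to $D^k$ relative to the boundary. So its class is trivial.

There remains the PL case with $k=4$, where $\Sigma=W\cup D^4$ is a homotopy 4-sphere. Suppose that $n\geq5$. The manifold $\Sigma$ is smoothable, and it bounds a compact contractible 5-manifold because $\Theta_4=0$ \cite{KM}. After triangulating, this is a 5-morphism $D^4\to W$ and an $h$-cobordism. It is invertible by Theorem \ref{thm invertible}(2), so the class of $W$ is trivial.

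Finally let $n=4$. Then equivalence of 4-morphisms is isomorphism relative to the boundary. By the disk theorem, $W\mapsto\Sigma$ is a bijection from the classes of contractible fillings to the classes of oriented homotopy 4-spheres. It takes composition to connected sum, so $\pi_4P_4=\Sch$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm objects}
There is a map $P_n\to B\PL(n)$ such that, for every $\xi\colon X\to BO(n)$, there is an equivalence of $E_\infty$-spaces
$$\iota\Bord_n^\xi\simeq\Sym(T^\xi),\qquad T^\xi=P_n\times_{B\PL(n)}X.$$
For $n\neq4$ the space $T^\xi$ is the PL frame bundle $\operatorname{fib}(u\xi)$ of $\xi$. For $n=4$ there is a fiber sequence
$$\operatorname{fib}(u\xi)\longrightarrow T^\xi\longrightarrow K(\Sch,4).$$
The same formula holds for $\Bord_n^{\PL,\theta}$, naturally in $\theta\colon X\to B\PL(n)$. In the topological case, $\iota\Bord_n^{\Top,\theta}\simeq\Sym(\operatorname{fib}\theta)$ for all $n$.
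\end{thm}

\begin{proof}
By Theorem \ref{thm smoothing} it suffices to treat $F=F^{\CAT,\theta}$ for $\CAT=\PL$ and $\CAT=\Top$.

\step{Reduction to contractible cells.}
Call a cell $M$ over $A$ \emph{thin} if $M|A'\subset M$ is a homotopy equivalence for every $A'\subset A$. Thin cells form a subpresheaf $F_{thin}\subset F$ which is a union of components. The restrictions in (F1) and (F3) preserve and reflect thinness. In (F2), if $M|A^-$ and $M|A^+$ are thin, then $M$ and its restrictions which meet both sides are homotopy pushouts along equivalences, so $M$ is thin. Hence $F_{thin}$ is a Segal presheaf.

All objects are thin, and so is every $h$-cobordism with thin boundary. By Theorem \ref{thm invertible}(1) and Lemma \ref{lem core}(1), we get $\iota NF\simeq\iota NF_{thin}$.

The restriction of a cell to a single interval in each direction is a finite set times a box. So a thin cell is a finite disjoint union of contractible thin cells, and its isomorphisms permute them. Let $F_{pt}^\theta$ be the Segal presheaf of contractible thin cells with $\theta$-structure. Disjoint union then gives an equivalence $\Sym(F_{pt}^\theta)\simeq F_{thin}$. By Proposition \ref{prop N} and Lemma \ref{lem core}(3),
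$$\iota NF\simeq\Sym\big(\iota NF_{pt}^\theta\big).$$
Without structure, $NF_{pt}$ has a connected space of objects. So $\iota NF_{pt}$ is the component of the point, that is, $P_n$ or $P_n^\Top$.

\step{The tangential structure.}
The assignment $M\mapsto\tau_M$ is functorial for isomorphisms and restrictions of cells. On $F_{pt}$ it takes values in contractible spaces over $B\CAT(n)$, and these form the $\infty$-groupoid $B\CAT(n)$. It therefore defines a map from $F_{pt}$ to the constant presheaf $B\CAT(n)$. For contractible $M$, the space $\Str_\theta(M)$ is the fiber of $\theta$ over the point $\tau_M$. Thus $F_{pt}^\theta\simeq F_{pt}\times_{B\CAT(n)}X$, naturally in $\theta$. Proposition \ref{prop N} and Lemma \ref{lem core}(2) give
$$\iota NF_{pt}^\theta\simeq\iota NF_{pt}\times_{B\CAT(n)}X,$$
and we conclude by Proposition \ref{prop point}.
\end{proof}

\begin{ex}
For $n\neq4$ the space $T^\xi$ is $\PL(n)/O(n)$ for unoriented, $\PL(n)/SO(n)$ for oriented, and $\PL(n)$ for framed bordisms. So the automorphism group of the point in $\Bord_n$ is $\Omega(\PL(n)/O(n))$, although the point has no automorphisms as a manifold.
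\end{ex}

\subsection{When the completion is needed}

\begin{cor}\label{cor complete}
Let $X$ be non-empty. The completion map $\PBord_n^\xi\to\Bord_n^\xi$ is an equivalence on spaces of objects if and only if $n\le3$. In particular, $\PBord_n^\xi$ is not complete for any $n\geq4$. If $\xi$ is orientable, then $\PBord_n^\xi$ is complete if and only if $n\le3$.
\end{cor}

\begin{proof}
Let $T=P_n\times_{B\PL(n)}BO(n)$, which is connected. On objects the completion map is $\Sym$ applied to
$$*\times_{BO(n)}X\longrightarrow T\times_{BO(n)}X=T^\xi.$$
This is a base change of $*\to T$ with non-empty target. So it is an equivalence if and only if $T$ is contractible.

For $n\le3$ we have $T\simeq\PL(n)/O(n)\simeq*$, by the theorems of Smale and Hatcher \cite{Hat83}. For all $n$ and $j\geq1$, (S1) and the Alexander trick give
$$\pi_{n+j}T\cong\pi_{n+j}\big(\PL(n)/O(n)\big)\cong\pi_jB\Diff_\partial(D^n).$$
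For $n=4$ and $j=2$ this group is non-zero by Watanabe's theorem \cite{Watanabe}. For $n\geq5$ the group $\pi_7T$ surjects onto $\Theta_7=\mathbb Z/28$. Indeed, for $n\geq7$ this is (S2) together with $\pi_7(\PL/O)=\Theta_7$. For $n=6$ it is the surjection $\pi_0\Diff_\partial(D^6)\to\Theta_7$. For $n=5$ we precompose this with $\pi_1\Diff_\partial(D^5)\to\pi_0\Diff_\partial(D^6)$, which is onto by Cerf's pseudoisotopy theorem \cite{Cerf}.

Now let $n\le3$, let $\xi$ be orientable, and put $\C=\PBord_n^\xi$. We use two facts about a compact orientable manifold $N$ of dimension at most two. Every $h$-cobordism on $N$ which is trivial over $\partial N$ is a product, by \cite[Chapter 10]{Hempel} and the Poincar\'e conjecture. And the concordance space of $N$ is contractible. For surfaces this follows from the Smale conjecture \cite{Hat83} and from the computation of the diffeomorphism groups of Haken manifolds by Waldhausen, Hatcher and Ivanov, see \cite{Hat76}.

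Structures extend uniquely over $h$-cobordisms. So by Lemma \ref{lem morphisms}, the $h$-cobordisms with a given source form a contractible space. Hence the degeneracy map identifies $\C_{(k-1)}$ with the subspace of $h$-cobordisms in $\C_{(k)}$. By Theorem \ref{thm invertible}(1) this subspace contains all invertible morphisms. Thus the Segal space $\C_{1,\dots,1,\bullet,0,\dots,0}$, with $\bullet$ in position $k$, is complete. The remaining Segal spaces $\C_{k_1,\dots,k_{i-1},\bullet,0,\dots,0}$ are limits of these and of constant ones, so they are complete too.
\end{proof}

\begin{rem}
We have not decided whether the unoriented $\PBord_3$ is complete. The argument above would need the same two facts for non-orientable surfaces, including $\R P^2$.
\end{rem}

\section{Fully extended framed topological field theories}\label{sec TFT}

Let $\Aut^\otimes(\Bord_n^\fr)$ be the group of symmetric monoidal autoequivalences of $\Bord_n^\fr$. An autoequivalence preserves the indecomposable elements of the free commutative monoid $\pi_0\Sym(T^\fr)$. So evaluation at the standard framed point is a map $\mathrm{ev}\colon\Aut^\otimes(\Bord_n^\fr)\to T^\fr$.

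\begin{thm}\label{thm action}
For every $n$, the action of $O(n)$ on $\Bord_n^\fr$ by change of framing extends to an action of $\PL(n)$. The composite
$$\PL(n)\longrightarrow\Aut^\otimes(\Bord_n^\fr)\xrightarrow{\ \mathrm{ev}\ }T^\fr$$
is an equivalence for $n\neq4$. For $n=4$ it is the inclusion of the fiber of $T^\fr\to K(\Sch,4)$, so it is an equivalence if and only if the Schoenflies conjecture holds.
\end{thm}

\begin{proof}
The automorphism group of the structure $*\to B\PL(n)$ is $\PL(n)$. It acts on $\Bord_n^{\PL,\fr}$ by functoriality, hence on $\Bord_n^\fr$ by Theorem \ref{thm smoothing}. Naturality in $\xi$ shows that this extends the action of $O(n)$. By the naturality in Theorem \ref{thm objects}, $T^\fr=P_n\times_{B\PL(n)}*$ is the principal $\PL(n)$-bundle over $P_n$ classified by $P_n\to B\PL(n)$, compatibly with the action. The composite in question is an orbit map, that is, the inclusion of a fiber. Now apply Proposition \ref{prop point}.
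\end{proof}

In particular $\PL(n)$ acts on the space of fully extended framed $n$-dimensional topological field theories with any given target. For $n\neq4$ it is a retract of the space $\Aut^\otimes(\Bord_n^\fr)$. The next statement is the only one in this note which depends on the Cobordism Hypothesis.

\begin{cor}
Assume the Cobordism Hypothesis for the target $\Bord_n^\fr$, that is, assume that evaluation at the point is an equivalence from the space of symmetric monoidal endofunctors of $\Bord_n^\fr$ to $\iota\Bord_n^\fr$. Then $\PL(n)\to\Aut^\otimes(\Bord_n^\fr)$ is an equivalence of groups for $n\neq4$, and
$$\Aut^\otimes(\Bord_4^\fr)/\PL(4)\simeq K(\Sch,4).$$
\end{cor}

\begin{proof}
By assumption, $\mathrm{ev}$ is an inclusion of components. It is surjective on $\pi_0$, because $P_n$ is connected and so $\PL(n)\to T^\fr$ is surjective on $\pi_0$. Hence $\mathrm{ev}$ is a $\PL(n)$-equivariant equivalence, and the homotopy orbits of $T^\fr$ are $P_n$.
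\end{proof}

Finally, Theorem \ref{thm smoothing} has no topological analog.

\begin{cor}
For $n\geq4$ the forgetful functor $\Bord_n^\fr\simeq\Bord_n^{\PL,\fr}\to\Bord_n^{\Top,\fr}$ is not an equivalence.
\end{cor}

\begin{proof}
By Theorem \ref{thm objects}, on cores the functor is $\Sym$ applied to a map $T^\fr\to\Top(n)$, whose restriction to $\PL(n)$ is the usual one. Since $P_n$ is 3-connected, $\pi_3\PL(n)\to\pi_3T^\fr$ is onto. On the other hand $\pi_3(\Top(n)/\PL(n))=\mathbb Z/2$, by \cite{KS} for $n\geq5$ and by \cite[8.7]{FQ} for $n=4$. Moreover $\pi_2\PL(n)=0$, by (S2) and $\PL(3)/O(3)\simeq*$. So $\pi_3\PL(n)\to\pi_3\Top(n)$ is not onto, and neither is $\pi_3T^\fr\to\pi_3\Top(n)$.
\end{proof}

\end{document}
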